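\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Energy-supercritical Hartree equation]{Global regularity and caustic crossing for the radial energy-supercritical Hartree equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the repulsive Hartree equation with kernel $|x|^{-\g}$. For every $\g\ge4$ and every dimension $n\ge3(\g+4)^2$, we prove that all radial data in the critical Sobolev space give global solutions which scatter. The equation is energy-supercritical for $\g>4$, and we assume neither smallness nor an a priori bound. The proof rests on a monotone quantity which lies above the energy in regularity and measures the incoming part of the wave. We then study the semiclassical equation with radial data focusing at a point, when the caustic is supercritical. We determine the limit on the whole final layer, beyond the breakdown of the WKB approximation, and the size of the focal spot. For data carried by a thin annulus we follow the limit through the focus.
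\end{abstract}
\maketitle

\section{Introduction}
We study the Hartree equation with a repulsive interaction,
\begin{equation}\label{eq:H}
 i\partial_tu+\frac12\Delta u=\lambda(|x|^{-\g}*|u|^2)u,\qquad (t,x)\in\R\times\R^n,\quad\lambda>0,
\end{equation}
and the limit $\eps\to0$ in the Cauchy problem
\begin{equation}\label{eq:sc}
 i\eps\partial_tu^\eps+\frac{\eps^2}2\Delta u^\eps=\lambda\eps^\alpha(|x|^{-\g}*|u^\eps|^2)u^\eps,
 \qquad u^\eps_{|t=0}=a_0(x)e^{-i\frac{|x|^2}{2\eps}}.
\end{equation}
The rays of these data meet at $(t,x)=(1,0)$. For the crossing of such a focus in linear and critical regimes, see \cite{Ca00,CMS}. The caustic is called supercritical if $\alpha<\g$. A supercritical focus is preceded by a cascade of phase shifts, found by Carles \cite{Ca07} for local nonlinearities and studied by Masaki \cite{Ma08} for \eqref{eq:sc}. Masaki's WKB approximation reaches the \emph{final layer} $1-t\sim\eps^{\alpha/\g}$. He also shows that it can break down there, because the limiting pressureless flow becomes singular. What happens later is left open in \cite[Section 2.1]{Ma08}. This problem has two parts.

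The first is whether the solution itself survives. The scaling of \eqref{eq:H} preserves the norm of $\dot H^{s_c}$, where
\[
 s_c=\frac\g2-1 .
\]
If $\g\le4$, then $s_c\le1$ and smooth solutions are global; see \cite{GV} for $\g<4$ and \cite{MXZ} for $\g=4$ and radial data. If $\g>4$, the equation is \emph{energy-supercritical}, and no conserved quantity controls a critical norm. Global existence is then known conditionally on an a priori bound in $\dot H^{s_c}$ \cite{Zh}, as for local nonlinearities \cite{KV}. For the latter there are also special classes of large global solutions \cite{BDSW}, but global regularity is false in general. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} turned singularities of the hydrodynamical limit into radial blow-up solutions of defocusing equations. See also \cite{Tao} for systems, and the preprint \cite{OAI} for stable blow-up.

The second part is to describe the limit. For pure states and singular kernels it is well understood before caustics \cite{AC,CM}. Beyond caustics one expects a Vlasov equation. Classical results of this kind concern mixed states \cite{LP} or one space dimension \cite{ZZM}.

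We answer the first question for radial data in high dimensions: in contrast with the local case, no singularity forms. We then treat the second question for radial data.

\subsection{Main result I}
\begin{assumption}\label{as:1}
$\g>0$ and $n\ge3(\g+4)^2$.
\end{assumption}

\begin{theorem}\label{thm:gwp}
Suppose Assumption \ref{as:1} and $\g\ge4$. For every radial $u_0\in\dot H^{s_c}(\R^n)$, equation \eqref{eq:H} has a global radial solution $u\in C(\R;\dot H^{s_c})$ with $u(0)=u_0$ and
\begin{equation}\label{eq:main}
 \int_\R\int_{\R^n}\frac{|u(t,x)|^2}{|x|^\g}\,dx\,dt\le C\norm{u_0}_{\dot H^{s_c}}^2,
\end{equation}
where $C=C(n,\g)$. Moreover:
\begin{enumerate}
\item The solution is unique among radial solutions in $C_t\dot H^{s_c}$ for which the integral in \eqref{eq:main} is finite on bounded time intervals.
\item It scatters: $e^{-it\Delta/2}u(t)$ converges in $\dot H^{s_c}$ as $t\to\pm\infty$.
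\item If $u_0\in H^s$ with $s\ge s_c$, then $u\in C(\R;H^s)$, $u$ scatters in $H^s$, and
\begin{equation}\label{eq:Hs}
 \sup_t\norm{u(t)}_{\dot H^s}\le\norm{u_0}_{\dot H^s}\exp\big(C_s\lambda\norm{u_0}_{\dot H^{s_c}}^2\big).
\end{equation}
If $u_0$ is in the Schwartz class $\mathcal S$, then $u\in C^\infty(\R;\mathcal S)$.
\end{enumerate}
\end{theorem}

The bound \eqref{eq:main} comes from a linear estimate in which the potential is arbitrarily large and depends on time in an arbitrary way. We call $V(t,x)$ \emph{admissible} if $V(t)=|x|^{-\g}*\mu_t$ with radial measures $\mu_t\ge0$, and if $t\mapsto\partial_x^\beta V(t)\in L^\infty$ is continuous for every $\beta$.

\begin{theorem}\label{thm:lin}
Suppose Assumption \ref{as:1}. Let $V$ be admissible, and let $u$ solve $i\partial_tu+\frac12\Delta u=Vu$ on $[t_0,t_1]$ with $u(t_0)\in\mathcal S$ radial. Then
\begin{align}
 \sup_{t_0\le t\le t_1}\norm{|x|^{-s}u(t)}_{L^2}&\le C\norm{u(t_0)}_{\dot H^s}&&\text{for }0\le s\le\tfrac\g2+1,\label{eq:lin1}\\
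 \int_{t_0}^{t_1}\norm{|x|^{-s-1}u(t)}_{L^2}^2\,dt&\le C\norm{u(t_0)}_{\dot H^s}^2&&\text{for }\tfrac34\le s\le\tfrac\g2+1.\label{eq:lin2}
\end{align}
The constant $C$ depends only on $n$ and $\g$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item To our knowledge, Theorem \ref{thm:gwp} is the first global regularity theorem for arbitrary large radial data for a scale-invariant energy-supercritical Schr\"odinger equation. The index $s_c$ can be as large as we like.
\item The Morawetz inequality of Lin and Strauss \cite{LS} is \eqref{eq:lin2} at the level $s=1/2$, with the norm on the right taken over all times. Here $s$ may exceed $1$, and only the initial datum appears.
\item The constants in Assumption \ref{as:1} are not optimized. However, the proof needs both radial symmetry and a large dimension, and it does not reach the Coulomb case $\g=n-2$.
\end{enumerate}
\end{remark}

\subsection{Main result II}
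We return to \eqref{eq:sc}. Put $\ell=\eps^{\alpha/\g}$ and $h=\eps/\ell$, and define $\Psi^h$ and $\psi^h$ by
\begin{equation}\label{eq:frames}
 \Psi^h(\sigma,y)=\ell^{\frac n2}u^\eps(1+\ell\sigma,\ell y)
 =|\sigma|^{-\frac n2}\psi^h\Big(-\frac1\sigma,\frac y{|\sigma|}\Big)e^{i\frac{|y|^2}{2h\sigma}} .
\end{equation}
For $t<1$, $\psi^h$ is the conformal transform used in \cite{Ca07,Ma08}, and its time variable is $\tau=-1/\sigma=\ell/(1-t)$. Both functions solve an equation
\begin{equation}\label{eq:w}
 ih\partial_tw+\frac{h^2}2\Delta w=\kappa(t)(|y|^{-\g}*|w|^2)w,
\end{equation}
with $\kappa=\lambda$ for $\Psi^h$ and $\kappa=\lambda|\tau|^{\g-2}$ for $\psi^h$. Also $\psi^h(\ell)=a_0$.

\begin{assumption}\label{as:2}
$1<\g<n-3$, $0<\alpha<\g$, and $a_0\in\mathcal S$ is radial and nonzero. Either $\g\le4$, or Assumption \ref{as:1} holds.
\end{assumption}

Under this assumption $u^\eps$ is global and smooth, by \cite{GV,MXZ} in the first case and by Theorem \ref{thm:gwp} in the second. Let $\mu$ be the image of $|a_0|^2dx$ under $x\mapsto|x|$. Let $F(r,r')$ be the outward force at radius $r$ due to a unit mass spread on the sphere of radius $r'$. The radial Vlasov equation associated with \eqref{eq:w} has the Lagrangian form
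\begin{equation}\label{eq:lag}
 \ddot X(t,r)=\kappa(t)\int F\big(X(t,r),X(t,r')\big)\,d\mu(r').
\end{equation}
We write $f_X(t)$ for the image of $|a_0|^2dx$ under $x\mapsto\big(X\frac x{|x|},\dot X\frac x{|x|}\big)$, where $X=X(t,|x|)$. The Wigner transform is
\[
 W^h[w](y,p)=(2\pi)^{-n}\int w(y+h\eta/2)\,\overline{w(y-h\eta/2)}\,e^{-ip\cdot\eta}\,d\eta .
\]

\begin{theorem}\label{thm:limit}
Suppose Assumption \ref{as:2}.
\begin{enumerate}
\item Equation \eqref{eq:lag} with $\kappa=\lambda\tau^{\g-2}$, $X(0,r)=r$ and $\dot X(0,r)=0$ has a unique solution on $[0,\infty)$ such that $X-r$ is nonnegative and bounded on bounded time intervals. For every $\tau>0$, $W^h[\psi^h(\tau)]\to f_X(\tau)$ in $\mathcal S'$ as $\eps\to0$.
\item For every $M>0$ there is $\delta>0$ with the following property. Let $\norm{a_0}_{L^2}^2=M$, and let $a_0$ be supported in $\{1-\delta\le|x|\le1+\delta\}$. Then $Z(\sigma,r)=|\sigma|X(1/|\sigma|,r)$, defined for $\sigma<0$ and $r\in\operatorname{supp}\mu$, extends to a positive solution of \eqref{eq:lag} with $\kappa=\lambda$ for all $\sigma\in\R$. We have $W^h[\Psi^h(\sigma)]\to f_Z(\sigma)$ for every $\sigma$. The limit $Z_+(r)=\lim_{\sigma\to\infty}Z(\sigma,r)/\sigma$ exists. For each $t>1$, $|u^\eps(t)|^2dx$ converges weakly to the image of $|a_0|^2dx$ under $x\mapsto(t-1)Z_+(|x|)\frac x{|x|}$.
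\end{enumerate}
\end{theorem}

The map $X(\tau,\cdot)$ always loses its monotonicity in finite time (Remark \ref{rem:caustic}). Thus the first part goes beyond the breakdown of the hydrodynamical flow, through caustics of any number and type.

The last result holds for all radial data, also after the focus. The operator $J^\eps=x/\eps+i(t-1)\nabla$ measures the oscillations other than the quadratic phase.

\begin{theorem}\label{thm:bounds}
Suppose Assumptions \ref{as:1} and \ref{as:2}, and $\g>2$. For small $\eps$, with constants independent of $\eps$ and $t$,
\begin{align}
 \norm{|x|^{-s}u^\eps(t)}_{L^2}&\le C(1-t)^{-s}&&(0\le t<1,\ 0\le s\le\tfrac\g2+1),\label{eq:b1}\\
 \norm{J^\eps u^\eps(t)}_{L^2}&\le C\eps^{\frac\alpha\g-1}&&(t\ge0),\label{eq:b2}\\
 \norm{xu^\eps(t)}_{L^2}&\simeq|t-1|+\eps^{\frac\alpha\g}&&(t\ge0).\label{eq:b3}
\end{align}
\end{theorem}

The absence of faster oscillations after the final layer is suggested in \cite[Section 2.1]{Ma08}, on the basis of a bound proved in \cite{Ma07} for $2\le\g<4$ and a restricted range of $\alpha$. Estimate \eqref{eq:b2} confirms it in our setting.

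Section \ref{sec:summary} summarizes the picture and explains the mechanism. Section \ref{sec:pre} contains preliminary results. Theorem \ref{thm:lin} is proved in Section \ref{sec:lin}, Theorem \ref{thm:gwp} in Section \ref{sec:gwp}, and the semiclassical results in Section \ref{sec:sc}.

\section{Summary}\label{sec:summary}
\subsection{The passage through a supercritical focus}
Suppose the hypotheses of Theorem \ref{thm:bounds}.
\smallbreak
$\bullet$ {\bf Before the final layer.} By \eqref{eq:b1}, the solution concentrates no faster than the linear one, whatever the strength of the interaction.
\smallbreak
$\bullet$ {\bf On the final layer.} At $t=1-T^{-1}\eps^{\alpha/\g}$, for every $T>0$, the limit is the Vlasov solution $f_X(T)$. The singularities of the hydrodynamical flow are caustics of this solution, and $u^\eps$ stays smooth.
\smallbreak
$\bullet$ {\bf At and after the focus.} The focal spot has size $\eps^{\alpha/\g}$, which is much larger than the linear size $\eps$. The solution leaves it as a spherical wave. For thin annuli the outgoing density is given by the classical scattering map $Z_+$. For general data mass may reach the origin when $t\ge1$, and we do not identify the limit there.

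\subsection{Why no singularity forms}
This subsection is heuristic. A radial Hartree potential pushes outward, so it cannot increase the inward velocity $-p_r$ of a classical particle. This fact is familiar for spherically symmetric plasmas \cite{Ho}. We therefore look for a quantity which counts $s$ derivatives of incoming waves only. With $\nu=(n-2)/2$, consider
\[
 \Big(\sqrt{p_r^2+R^2/r^2}-p_r\Big)^{2s}.
\]
It decreases under every outward kick. It also decreases under the radial Hamiltonian $p_r^2+\nu^2/r^2$, provided that $R^2\le2\nu^2$.

After quantization, the first property must hold without any error term, since the potential can be arbitrarily large. We shall prove this when $R$ is large in terms of $\g$. The two requirements on $R$ are compatible in high dimension.

\section{Preliminary results}\label{sec:pre}
Inner products are antilinear in the first variable, and $\langle A\rangle=(1+A^2)^{1/2}$.

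\subsection{Radial potentials}
If $0<\beta<n-1$, the mean of $|x-y|^{-\beta}$ over the sphere $|y|=a$ is at most $C\max(|x|,a)^{-\beta}$. If $\beta\le n-2$ one can take $C=1$, since $|x|^{-\beta}$ is superharmonic. Hence, for $\g<n-3$ and radial $u$,
\begin{equation}\label{eq:V0}
 \norm{|x|^{-\g}*|u|^2}_{L^\infty}=\int|x|^{-\g}|u|^2dx .
\end{equation}
Moreover, $F$ is $C^1$ on $(0,\infty)^2$, homogeneous of degree $-\g-1$, and
\begin{equation}\label{eq:F}
 0<F(r,r')\le C\max(r,r')^{-\g-1},\qquad|\nabla F(r,r')|\le C\max(r,r')^{-\g-2}.
\end{equation}
Positivity follows from strict superharmonicity and Gauss' formula.

In the variable $z=\log|x|$, all radial Hartree potentials are positive superpositions of translates of one regular profile. Put $C_0=1$ and $C_j=\prod_{i=1}^j(\g+4i)$.

\begin{lemma}\label{lem:profile}
Suppose Assumption \ref{as:1}, and let $K=\lceil2\g+8\rceil$. There is a positive integrable function $\phi\in C^{K-1}(\R)$ such that
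\begin{equation}\label{eq:phi}
 |\phi^{(j)}|\le C_j\phi\qquad(0\le j\le K-1),
\end{equation}
with the following property. Set $v(z)=\int_z^\infty\phi$. If $V$ is bounded and is the convolution of $|x|^{-\g}$ with a nonnegative radial measure, then $V(e^z)=\int v(z-c)\,d\varpi(c)$ for a finite measure $\varpi\ge0$.
\end{lemma}

\begin{proof}
Let $\phi_0=e^{-\g z}\mathbf 1_{z>0}$, define
\[
 \phi_j(z)=\int_0^\infty2je^{-2jy}\phi_{j-1}(z+y)\,dy,
\]
and put $\phi=\phi_K$. Each function $e^{\g z}\phi_j$ is nondecreasing. It follows that $\phi_{j-1}\le(1+\frac\g{2j})\phi_j$. Also $\phi_j'=2j(\phi_j-\phi_{j-1})$. An inequality $|\phi_j^{(i)}|\le C_i\phi_j$ passes from $\phi_j$ to $\phi_{j+1}$ by convolution. By induction, almost everywhere,
\[
 |\phi_j^{(j)}|\le2jC_{j-1}(\phi_j+\phi_{j-1})\le(4j+\g)C_{j-1}\phi_j=C_j\phi_j .
\]
This proves \eqref{eq:phi}.

Let $v_1(z)$ be the mean of $|x-y|^{-\g}$ over $|y|=1$, for $|x|=e^z$. The composition formula for Riesz kernels \cite[Chapter V]{St} gives, for $0<\Re\zeta<\g$,
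\[
 \int v_1(z)e^{\zeta z}dz=c\,\frac{\Gamma(\frac\zeta2)\Gamma(\frac{\g-\zeta}2)}{\Gamma(\frac{n-\zeta}2)\Gamma(\frac{n-\g+\zeta}2)},\qquad c>0 .
\]
On the other hand, $\int ve^{\zeta z}dz=\zeta^{-1}(\g-\zeta)^{-1}\prod_{j=1}^K\frac{2j}{2j+\zeta}$. The quotient of these two transforms is a positive multiple of
\[
 \frac{\Gamma(K+1+\frac\zeta2)}{\Gamma(\frac{n-\g}2+\frac\zeta2)}\cdot\frac{\Gamma(1+\frac\g2-\frac\zeta2)}{\Gamma(\frac n2-\frac\zeta2)} .
\]
We have $\frac{n-\g}2>K+1$ and $\frac n2>1+\frac\g2$. By Euler's Beta integral, each of the two factors is the Laplace transform of a finite positive measure. So $v_1$ is the convolution of $v$ with such a measure. Finally, if $\pi$ is the distribution of the radius under the given measure, then $V(e^z)=\int v_1(z-\log a)\,a^{-\g}d\pi(a)$ and $\int a^{-\g}d\pi=V(0)<\infty$.
\end{proof}

\subsection{The Mellin transform}
For radial $u\in\mathcal S$ put
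\[
 \widetilde u(\zeta)=\int_0^\infty u(r)r^{\frac n2-i\zeta}\frac{dr}r .
\]
This function is holomorphic for $\Im\zeta>-n/2$ and decreases rapidly as $|\Re\zeta|\to\infty$, locally uniformly in $\Im\zeta$. For $0\le s<n/2$, the function $A\mapsto\widetilde u(A-is)$ is the Fourier transform of $e^{(\frac n2-s)z}u(e^z)$. Thus
\begin{equation}\label{eq:Plan}
 \int_\R|\widetilde u(A-is)|^2dA=c_n\norm{|x|^{-s}u}_{L^2}^2 .
\end{equation}
Integration by parts gives, with $\nu=(n-2)/2$,
\begin{equation}\label{eq:Lap}
 \widetilde{(-\Delta u)}(\zeta)=\big((\zeta-i)^2+\nu^2\big)\widetilde u(\zeta-2i),\qquad\Im\zeta>2-\tfrac n2 .
\end{equation}
The action of $|\nabla|^s$ on powers of $|x|$ (see \cite{Ya}) gives
\[
 \big|\widetilde{|\nabla|^su}(A)\big|=2^s\left|\frac{\Gamma(\frac n4+\frac s2+\frac{iA}2)}{\Gamma(\frac n4-\frac s2-\frac{iA}2)}\right||\widetilde u(A-is)| .
\]
By Stirling's formula,
\begin{equation}\label{eq:Sob}
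 \int_\R\langle A\rangle^{2s}|\widetilde u(A-is)|^2dA\simeq\norm u_{\dot H^s}^2 .
\end{equation}

\subsection{A trilinear estimate}
Define
\[
 T(f_1,f_2,f_3)=\big(|x|^{-\g}*(f_1\overline{f_2})\big)f_3,\qquad\norm f_Y=\sup_y\norm{|x-y|^{-\g/2}f}_{L^2_x}.
\]
Hardy's inequality gives $\norm f_Y\le C\norm f_{\dot H^{\g/2}}$. For radial $f$, \eqref{eq:V0} gives $\norm f_Y=\norm{|x|^{-\g/2}f}_{L^2}$.

\begin{lemma}\label{lem:tri}
For $s\ge0$,
\[
 \norm{T(f_1,f_2,f_3)}_{\dot H^s}\le C_s\sum_{i=1}^3\norm{f_i}_{\dot H^s}\prod_{j\ne i}\norm{f_j}_Y .
\]
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality to
\[
 \iint|x-y|^{-\g}|f_1(y)||f_2(y)||f_3(x)||w(x)|\,dx\,dy,
\]
pairing each function of $y$ with a function of $x$. This gives
\begin{equation}\label{eq:T2}
 \norm{T(f_1,f_2,f_3)}_{L^2}\le\norm{f_i}_{L^2}\prod_{j\ne i}\norm{f_j}_Y\qquad\text{for each }i .
\end{equation}
The norm of $Y$ is translation invariant, so the Littlewood--Paley operators $P_{\le N}$ are uniformly bounded on $Y$. Write $T$ as the telescoping sum, over dyadic $N$, of
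\[
 T_N=T(P_{\le N}f_1,P_{\le N}f_2,P_{\le N}f_3)-T(P_{\le N/2}f_1,P_{\le N/2}f_2,P_{\le N/2}f_3).
\]
The spectrum of $T_N$ lies in $\{|\xi|\le CN\}$. By \eqref{eq:T2},
\[
 \norm{T_N}_{L^2}\le C\sum_i\norm{P_Nf_i}_{L^2}\prod_{j\ne i}\norm{f_j}_Y .
\]
For $s>0$ we conclude from $\norm{\sum T_N}_{\dot H^s}^2\le C_s\sum N^{2s}\norm{T_N}_{L^2}^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:lin}}\label{sec:lin}
\subsection{Strategy}
We fix
\[
 \g_*=\g+4,\qquad R=2\g_*^2 .
\]
Until the last step, $m=2s$ is a number such that
\begin{equation}\label{eq:m}
 N:=m+\tfrac12\text{ is an integer},\qquad\tfrac32\le m\le\g+3 .
\end{equation}
Assumption \ref{as:1} gives $\nu\ge\frac32\g_*^2-1$. Since $2s^2\le\g_*^2/2$ and $\g_*>4$, we obtain
\begin{equation}\label{eq:nu}
 2(\nu^2-s^2)>R^2+2,\qquad s+2<n/2 .
\end{equation}
With a small $\delta>0$ to be chosen, set
\[
 g_0(A)=\Big(\sqrt{(A+1)^2+R^2}-(A+1)\Big)^m,\qquad g=g_0+\delta,
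\]
and
\[
 \mathcal G(u,w)=\int_\R g(A)\,\overline{\widetilde u(A-is)}\,\widetilde w(A-is)\,dA .
\]
The variable $A$ represents the generator of dilations, and $A<0$ corresponds to incoming waves. By \eqref{eq:Plan} and \eqref{eq:Sob},
\begin{equation}\label{eq:Gbounds}
 c\norm{|x|^{-s}u}_{L^2}^2\le\mathcal G(u,u)\le C\norm u_{\dot H^s}^2 .
\end{equation}
For an admissible potential, the linear flow preserves radial Schwartz functions. Along it,
\begin{equation}\label{eq:dG}
 \frac d{dt}\mathcal G(u,u)=\Im\mathcal G(u,-\Delta u)+2\Im\mathcal G(u,Vu).
\end{equation}
We show that both terms on the right have the good sign.

Positive commutators for repulsive potentials go back to Lavine \cite{La}. Soffer \cite{So} obtained exact monotonicity from bounded functions of the dilation generator, for dilation analytic potentials. The positivity of $i[f(P),g(Q)]$ was studied by Howland \cite{How} and Kato \cite{Ka}. Our potentials need not be analytic and our weight is unbounded, so we give a direct argument.

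\subsection{The commutator with the potential}
Let $D=-i\partial_z$ and $\Theta(A)=\int_A^\infty(R^2+B^2)^{-N}dB$.

\begin{proposition}\label{prop:comm}
Let $v$ be as in Lemma \ref{lem:profile}. Then $\Im\langle\Theta(D)f,vf\rangle\le0$ for all $f\in L^2(\R)$.
\end{proposition}

\begin{proof}
Both $\Theta(D)$ and $v$ are bounded operators. By density we may take $f=(R+\partial_z)^Nw$ with $w\in C_0^\infty(\R)$. Let $k$ and $\check\Theta$ be the inverse Fourier transforms of $(R^2+A^2)^{-N}$ and $\Theta$. Then $z\check\Theta(z)=-ik(z)$, and therefore
\[
 -2\Im\langle\Theta(D)f,vf\rangle=\iint\overline{f(z)}\,\Lambda(z,z')\,k(z-z')\,f(z')\,dz\,dz'=:Q,
\]
where
\[
 \Lambda(z,z')=\frac{v(z')-v(z)}{z-z'}=\int_0^1\phi\big(\theta z+(1-\theta)z'\big)\,d\theta .
\]
Since $2N\le2\g+7\le K-1$, we have $\Lambda\in C^{2N}$. We move the derivatives from $w$ to the kernel. Leibniz' rule gives
\[
 Q=\sum_{a,b=0}^N(-1)^{a+b}\binom Na\binom Nb\iint\overline{w(z)}\,\partial_z^a\partial_{z'}^b\Lambda(z,z')\,k_{a,b}(z-z')\,w(z')\,dz\,dz',
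\]
where $k_{a,b}=(R-\partial)^{N-a}(R+\partial)^{N-b}k$. The Fourier transform of $k_{a,b}$ is $(R-iA)^{-a}(R+iA)^{-b}$. So $k_{0,0}$ is the Dirac mass, and the term $a=b=0$ equals
\[
 Q_0=\int\phi|w|^2dz .
\]
The other $k_{a,b}$ are convolutions of $a$ copies of $e^{Rz}\mathbf 1_{z<0}$ and $b$ copies of $e^{-Rz}\mathbf 1_{z>0}$. Hence they are nonnegative, and
\[
 \int k_{a,b}(z)e^{\g_*|z|/2}dz\le(R-\g_*/2)^{-a-b}.
\]

By \eqref{eq:phi}, $|(\log\phi)'|\le\g_*$. For $z''$ between $z$ and $z'$ this gives $\phi(z'')\le\sqrt{\phi(z)\phi(z')}\,e^{\g_*|z-z'|/2}$. Since $\int_0^1\theta^a(1-\theta)^bd\theta=a!\,b!/(a+b+1)!$, we obtain
\[
 |\partial_z^a\partial_{z'}^b\Lambda|\le C_{a+b}\,\frac{a!\,b!}{(a+b+1)!}\sqrt{\phi(z)\phi(z')}\,e^{\g_*|z-z'|/2}.
\]
We apply Young's inequality to $\sqrt\phi\,|w|$ and use $\binom Naa!\le N^a$. There are at most $j+1$ pairs with $a+b=j$. With $q=N/(R-\g_*/2)$, we find
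\[
 |Q-Q_0|\le Q_0\sum_{j\ge1}\frac{C_j}{j!}q^j=Q_0\big((1-4q)^{-\g_*/4}-1\big).
\]
The last identity is the binomial series. It applies because $N\le\g_*-\frac12$ gives $q\le1/(2\g_*)<1/4$. By Bernoulli's inequality, $(1-4q)^{\g_*/4}\ge1-\g_*q\ge\frac12$. Thus $|Q-Q_0|\le Q_0$, and $Q\ge0$.
\end{proof}

\begin{lemma}\label{lem:pot}
If $V$ is admissible and $u\in\mathcal S$ is radial, then $\Im\mathcal G(u,Vu)\le0$.
\end{lemma}

\begin{proof}
We first write $g_0$ as a positive superposition of translates of $\Theta$. Let $\rho=\sqrt{A^2+R^2}$. Integration by parts and the substitution $b=t^2$ give
\begin{align*}
 m\int_0^\infty b^{m-1}\Theta(A+b)\,db
 &=\int_0^\infty b^m\big(R^2+(A+b)^2\big)^{-m-\frac12}db\\
 &=2\int_0^\infty\big((t-\rho/t)^2+2(\rho+A)\big)^{-m-\frac12}dt\\
 &=\int_\R\big(\eta^2+2(\rho+A)\big)^{-m-\frac12}d\eta=c(\rho+A)^{-m}.
\end{align*}
The third equality is the Cauchy--Schl\"omilch substitution $\eta=t-\rho/t$. Since $(\rho+A)^{-1}=R^{-2}(\rho-A)$, we get
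\[
 g_0(A)=c'\int_0^\infty b^{m-1}\Theta(A+1+b)\,db,\qquad c'>0 .
\]

Put $f(z)=e^{(\frac n2-s)z}u(e^z)$, which is a Schwartz function. Then
\[
 \mathcal G(u,Vu)=2\pi\langle g(D)f,V(e^z)f\rangle .
\]
The constant $\delta$ does not contribute to the imaginary part. By Lemma \ref{lem:profile} and Fubini's theorem, the rest is a positive superposition of the numbers $\Im\langle\Theta(D+b)f,v(\cdot-c)f\rangle$. After a modulation and a translation of $f$, each of them is nonpositive by Proposition \ref{prop:comm}.
\end{proof}

\subsection{The commutator with the Laplacian}
\begin{lemma}\label{lem:lap}
If $\delta>0$ is small, then for all radial $u\in\mathcal S$,
\[
 \Im\mathcal G(u,-\Delta u)\le-c\norm{|x|^{-s-1}u}_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Let $U(\zeta)=\widetilde u(\zeta-is-i)$, $U^*(\zeta)=\overline{U(\bar\zeta)}$, and $P(\zeta)=(\zeta-is)^2+\nu^2$. By \eqref{eq:Lap},
\[
 \mathcal G(u,-\Delta u)=\int_\R g(A)\,(U^*PU)(A-i)\,dA=\int_\R g(A+i)P(A)|U(A)|^2dA .
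\]
The shift of contour is allowed because $s+2<n/2$, and because $g$ is holomorphic and of polynomial growth for $|\Im A|<R$. In view of \eqref{eq:Plan}, it remains to prove
\begin{equation}\label{eq:sym}
 -\Im\big(g(A+i)P(A)\big)\ge c>0\qquad(A\in\R).
\end{equation}

Write $A+1+i=R\sinh(b+i\theta)$ with $b\in\R$ and $0<\theta<\pi/2$. Then $g_0(A+i)=R^me^{-m(b+i\theta)}$, and
\[
 R\sinh b\cos\theta=A+1,\qquad R\cosh b\sin\theta=1 .
\]
In particular $\sin\theta\le1/R$, so that $m\theta<\pi/4$. Also $(A+1)\tan\theta=\tanh b$, whence
\[
 \frac1{\sin^2\theta}=R^2+(A+1)^2+\tanh^2b .
\]
Consequently $\theta\ge1/\varrho$, where $\varrho^2=R^2+1+(A+1)^2$.

Next, $P(A)=A^2+\nu^2-s^2-imA$ has positive real part, and
\[
 D_0(A):=-\Im\big(g_0(A+i)P(A)\big)=|g_0(A+i)|\,|P(A)|\sin\big(m\theta-\arg P(A)\big).
\]
If $A\ge0$, then $-\pi/2<\arg P\le0$, so $D_0(A)>0$. If $A=-a\le0$, then $0\le\arg P\le ma/(a^2+\nu^2-s^2)$. We use
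\[
 a\varrho\le\frac{a^2+\varrho^2}2=a^2-a+\frac{R^2+2}2
\]
together with \eqref{eq:nu}, and find
\[
 \frac\pi4>m\theta-\arg P\ge m\,\frac{a^2+\nu^2-s^2-a\varrho}{\varrho\,(a^2+\nu^2-s^2)}\ge c\langle a\rangle^{-2}.
\]
Since $|g_0(A+i)||P(A)|\simeq\langle a\rangle^{m+2}$ in this region, $D_0(A)\ge c\langle A\rangle^m$ for $A\le0$.

The left side of \eqref{eq:sym} equals $D_0(A)+\delta mA$. As $m\ge1$, it has a positive lower bound on $A\le0$ when $\delta$ is small. On $A\ge0$ it is continuous, positive, and tends to infinity. This proves \eqref{eq:sym}.
\end{proof}

\subsection{Completion of the proof}
By \eqref{eq:dG} and Lemmas \ref{lem:pot} and \ref{lem:lap},
\[
 \frac d{dt}\mathcal G(u,u)+c\norm{|x|^{-s-1}u}_{L^2}^2\le0 .
\]
Together with \eqref{eq:Gbounds}, this gives \eqref{eq:lin1} and \eqref{eq:lin2} whenever $m=2s$ satisfies \eqref{eq:m}. This includes $m=3/2$ and some $m\in[\g+2,\g+3]$. For $s=0$, \eqref{eq:lin1} is the conservation of mass.

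Let $S(t)$ be the propagator of the linear equation. We apply the three lines theorem to the families
\[
 |x|^{-\zeta}S(t)|\nabla|^{-\zeta}:L^2_{\mathrm{rad}}\to L^2_x,\qquad
 |x|^{-\zeta-1}S(\cdot)|\nabla|^{-\zeta}:L^2_{\mathrm{rad}}\to L^2_{t,x},
\]
acting first on data whose Fourier transform is in $C_0^\infty(\R^n\setminus\{0\})$. Imaginary powers of $|x|$ and $|\nabla|$ are unitary, so we obtain the estimates for all intermediate $s$. Density and Fatou's lemma extend them to all radial Schwartz data. \qed

\section{Proof of Theorem \ref{thm:gwp}}\label{sec:gwp}
We write $T(u)=T(u,u,u)$. Negative times are treated by complex conjugation.

\subsection*{Step 1}
Let $u_0\in\mathcal S$ be radial. By Lemma \ref{lem:tri} and Hardy's inequality, $T$ is a bounded trilinear map on $H^k$ for $k\ge\g/2$. Picard iteration gives a unique maximal solution, which is radial. Lemma \ref{lem:tri} and Gronwall's inequality give, for all $s\ge0$,
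\begin{equation}\label{eq:gron}
 \norm{u(t)}_{\dot H^s}\le\norm{u_0}_{\dot H^s}\exp\Big(C_s\lambda\int_0^t\norm{u}_Y^2\,dt'\Big).
\end{equation}
Hence $u$ is in every $H^k$, and it can be continued as long as the integral is finite.

By Hardy's inequality, every derivative of $V=\lambda|x|^{-\g}*|u|^2$ is bounded and continuous in time. So $V$ is admissible on compact subintervals of the lifespan, and $u(t)\in\mathcal S$. We apply \eqref{eq:lin2} with $s=s_c\ge1$. Since $s_c+1=\g/2$,
\[
 \int_0^t\norm u_Y^2\,dt'=\int_0^t\norm{|x|^{-\g/2}u}_{L^2}^2\,dt'\le C\norm{u_0}_{\dot H^{s_c}}^2 .
\]
Therefore $u$ is global and satisfies \eqref{eq:main} and \eqref{eq:Hs}.

\subsection*{Step 2}
For an interval $I$, let $\mathcal X(I)$ be the space of radial functions in $C_b(I;\dot H^{s_c})\cap L^2(I;Y)$. Theorem \ref{thm:lin} with $V=0$ shows that $e^{it\Delta/2}$ maps $\dot H^{s_c}_{\mathrm{rad}}$ boundedly into $\mathcal X(\R)$. By Minkowski's inequality, the Duhamel operator maps $L^1(I;\dot H^{s_c}_{\mathrm{rad}})$ boundedly into $\mathcal X(I)$.

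Let $u,w\in\mathcal X(I)$ be two solutions and $t_0\in I$. Let $\eta$ be the sum of their norms in $L^2(I;Y)$, and let $B$ bound the sum of their norms in $L^\infty(I;\dot H^{s_c})$. Lemma \ref{lem:tri} yields
\[
 \norm{u-w}_{\mathcal X(I)}\le C\norm{u(t_0)-w(t_0)}_{\dot H^{s_c}}+C\lambda\eta(\eta+B)\norm{u-w}_{\mathcal X(I)} .
\]
We divide the time axis into finitely many intervals on which $C\lambda\eta(\eta+B)\le1/2$. This proves uniqueness.

For Schwartz data, Step 1 bounds the number of intervals in terms of the $\dot H^{s_c}$ norms of the data. So the solution map into $\mathcal X(\R)$ is Lipschitz on bounded sets of $\dot H^{s_c}_{\mathrm{rad}}$, and it extends by density. The limits are solutions, because $T:\mathcal X(\R)\to L^1(\R;\dot H^{s_c})$ is continuous. They satisfy \eqref{eq:main}, and they scatter since $T(u)\in L^1(\R;\dot H^{s_c})$.

If $u_0\in H^s$ with $s\ge s_c$, we approximate it in $H^s$ and obtain \eqref{eq:Hs} together with a bound in $L^2$. Lemma \ref{lem:tri} then gives $T(u)\in L^1(\R;H^s)$. Continuity and scattering in $H^s$ follow. \qed

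\section{Proofs of Theorems \ref{thm:limit} and \ref{thm:bounds}}\label{sec:sc}
\subsection{The classical flow}
Let $M=\norm{a_0}_{L^2}^2$. If $X_1,X_2\ge r$, then \eqref{eq:F} gives
\begin{multline}\label{eq:lip}
 \int\big|F(X_1(r),X_1(r'))-F(X_2(r),X_2(r'))\big|\,d\mu(r')\\
 \le C\norm{X_1-X_2}_{L^\infty}\int r^{-\g-2}d\mu(r),
\end{multline}
and the last integral is finite. The force is positive and bounded, and $\tau^{\g-2}$ is locally integrable. So Picard iteration in the set $\{X\ge r\}$ gives the unique global solution $X$ of Theorem \ref{thm:limit}(1). Likewise, \eqref{eq:lag} is a locally Lipschitz differential equation in the set of bounded functions on $\operatorname{supp}\mu$ which have a positive lower bound.

\begin{remark}\label{rem:caustic}
Suppose that $X(\tau,\cdot)$ is nondecreasing for all $\tau$. Since $X(\cdot,1)$ is positive, increasing and strictly convex, $X(\tau,r)\ge\max(r,c\tau)$ for $r\ge1$. By \eqref{eq:F},
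\[
 \dot X(\tau,r)\le C\int_0^\infty\tau^{\g-2}\max(r,c\tau)^{-\g-1}d\tau=C'r^{-2}.
\]
For large $r$ this contradicts $X(\tau,r)\ge c\tau$. So characteristics cross in finite time.
\end{remark}

\subsection{Transport away from the origin}
\begin{lemma}\label{lem:wig}
Let $I=[t_0,t_1]$, let $0\le\kappa\in L^1(I)$, and let $X$ solve \eqref{eq:lag} on $I$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $X(t_0,r)=r$, $\dot X(t_0,r)=0$, and $X-r$ is nonnegative and bounded;
\item[(b)] $X$ and $\dot X$ are bounded and $X\ge c>0$ on $I\times\operatorname{supp}\mu$.
\end{enumerate}
Let $w^h$ be smooth radial solutions of \eqref{eq:w} of mass $M$, on intervals $[t_0^h,t_1^h]\subset I$ with $t_j^h\to t_j$. Suppose $W^h[w^h(t_0^h)]\to f_X(t_0)$. If $t^h\in[t_0^h,t_1^h]$ and $t^h\to t$, then $W^h[w^h(t^h)]\to f_X(t)$, and $|w^h(t^h)|^2$ converges weakly to the spatial marginal of $f_X(t)$.
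\end{lemma}

\begin{proof}
We use two facts from \cite{LP}. Limits of Wigner transforms are nonnegative measures. Their spatial marginals are dominated by the corresponding weak limits of $|w^h|^2$, so their mass is at most $M$.

The field $E^h=-\nabla(|y|^{-\g}*|w^h|^2)$ is radial and points outward. By \eqref{eq:F},
\begin{equation}\label{eq:E}
 |E^h|\le CM|y|^{-\g-1},\qquad|\nabla E^h|\le CM|y|^{-\g-2}.
\end{equation}
Let $\varphi(y,p)$ be a test function whose Fourier transform in $p$ is smooth and compactly supported in $\{y\ne0\}$. The Wigner equation and Taylor's formula give
\[
 \frac d{dt}\langle W^h,\varphi\rangle=\langle W^h,p\cdot\nabla_y\varphi+\kappa E^h\cdot\nabla_p\varphi\rangle+O(h\kappa),
\]
where $W^h=W^h[w^h(t)]$. The right side is $O(1+\kappa)$. Along a subsequence, therefore, $W^h\to f(t)$ on $\{y\ne0\}$ uniformly in $t$. We may also assume that $E^h\to E$ weakly-$*$ in $L^\infty_{\mathrm{loc}}(I\times\{y\ne0\})$. The limit $E$ is radial, points outward, and satisfies \eqref{eq:E}.

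To pass to the limit in the product, approximate $E^h(t,y)$ by $\sum_iE^h(t,y_i)\chi_i(y)$, where $(\chi_i)$ is a fine partition of unity. By \eqref{eq:E} the error is small uniformly in $h$. We obtain
\[
 \partial_tf+p\cdot\nabla_yf+\kappa E\cdot\nabla_pf=0\quad\text{on }\{y\ne0\},\qquad f(t_0)=f_X(t_0).
\]
The field $E$ is locally Lipschitz in $y$, so $f$ is transported along those characteristics which stay in $\{y\ne0\}$.

Let $X_1$ be the radial characteristics of $\kappa E$ with the same initial values as $X$. As long as they avoid the origin, $f(t)\ge f_{X_1}(t)$. The right side has mass $M$, so equality holds and no mass is left over. Hence $W^h$ converges to $f_{X_1}(t)$ on the whole phase space, and $|w^h(t)|^2$ converges to its marginal. This identifies $E$, and shows that $X_1$ solves \eqref{eq:lag}.

In case (a), $X_1\ge r$ on $I$ because $E$ points outward, and $X_1=X$ by \eqref{eq:lip}. In case (b), $X_1=X$ as long as $X_1\ge c/2$, and hence on all of $I$ by continuity. The limit does not depend on the subsequence, which proves the lemma.
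\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
We have $\psi^h(\ell)=a_0$, $\ell\to0$, and $W^h[a_0]\to|a_0|^2dx\otimes\delta_{p=0}$. Part (1) follows from Lemma \ref{lem:wig}(a).

For part (2), note that \eqref{eq:frames} acts on Wigner transforms by a linear symplectic change of variables. By the homogeneity of $F$, the corresponding change $Z(\sigma)=|\sigma|X(-1/\sigma)$ exchanges the two versions of \eqref{eq:lag}.

Let $X_0(\tau)$ be the solution which does not depend on $r$ and starts from $(1,0)$. The associated $Z_0$ solves
\[
 \ddot Z_0=\lambda MF(1,1)Z_0^{-\g-1}.
\]
By conservation of energy, $Z_0$ is global and bounded away from zero, and $\dot Z_0(\sigma_1)>0$ for some $\sigma_1>0$. We apply continuous dependence first for $\tau\in[0,1]$ and then for $\sigma\in[-1,\sigma_1]$. If $\delta$ is small, it shows that $Z$ exists up to $\sigma_1$, and that $Z\ge c$ and $\dot Z(\sigma_1)\ge c$ uniformly on $\operatorname{supp}\mu$. Since $\ddot Z>0$, it follows that $Z\ge c(1+\sigma-\sigma_1)$ afterwards. Then $\ddot Z$ is integrable by \eqref{eq:F}. So $Z$ is global, and $Z_+$ exists and is at least $c$.

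Part (1) gives $W^h[\Psi^h(\sigma)]\to f_Z(\sigma)$ for $\sigma<0$. Lemma \ref{lem:wig}(b), started at $\sigma=-1$, gives the same for all $\sigma\ge0$.

Finally, consider $\psi^h$ for $\tau\in[-1,0)$, which corresponds to $\sigma\ge1$. The function $X_+(\tau)=|\tau|Z(1/|\tau|)$ is bounded above and below, and it solves \eqref{eq:lag} with the integrable coefficient $\lambda|\tau|^{\g-2}$. So it extends to $\tau=0$ with bounded velocity, and $X_+(0)=Z_+$. For fixed $t>1$ we have
\[
 |u^\eps(t,x)|^2=(t-1)^{-n}\Big|\psi^h\Big(-\frac\ell{t-1},\frac x{t-1}\Big)\Big|^2,\qquad-\frac\ell{t-1}\to0 .
\]
Lemma \ref{lem:wig}(b) on $[-1,0]$ gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:bounds}}
After the change of time $\tau\mapsto h\tau$, the function $\psi^h$ solves the linear equation of Theorem \ref{thm:lin} with an admissible potential. Since the constant in \eqref{eq:lin1} does not depend on the potential,
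\[
 \norm{|y|^{-s}\psi^h(\tau)}_{L^2}\le C\norm{a_0}_{\dot H^s}\qquad(\tau\ge\ell).
\]
This is \eqref{eq:b1}.

Put
\[
 \Pi(t)=\lambda\eps^\alpha\iint\frac{|u^\eps(t,x)|^2|u^\eps(t,y)|^2}{|x-y|^\g}\,dx\,dy,\qquad
 \mathcal Q(t)=\norm{\eps J^\eps u^\eps}_{L^2}^2+(t-1)^2\Pi(t).
\]
The conservation of energy and the pseudo-conformal law (see \cite{GV}) read
\[
 \norm{\eps\nabla u^\eps}_{L^2}^2+\Pi=\norm{xa_0}_{L^2}^2+o(1),\qquad\mathcal Q'=(\g-2)(1-t)\Pi,
\]
where $o(1)$ is independent of $t$. With \eqref{eq:V0} and \eqref{eq:b1} for $s=\g/2$, we get
\[
 \Pi(t)\le C\min\big(1,\ell^\g(1-t)^{-\g}\big)\qquad(0\le t<1).
\]
Moreover, $\mathcal Q(0)\le C(\eps^2+\eps^\alpha)\le C\ell^2$. As $\g>2$, integration gives $\mathcal Q\le C\ell^2$ on $[0,1]$. For $t\ge1$, $\mathcal Q$ is nonincreasing. This proves \eqref{eq:b2}.

The upper bound in \eqref{eq:b3} follows from $x=\eps J^\eps-i(t-1)\eps\nabla$. Jensen's inequality gives
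\[
 C\ge\Pi\ge c\,\ell^\g\norm{xu^\eps}_{L^2}^{-\g},
\]
so that $\norm{xu^\eps}_{L^2}\ge c\ell$ at all times. If $|t-1|/\ell$ is large, then $\Pi\le C\ell^2(t-1)^{-2}$ is small, and hence $\norm{\eps\nabla u^\eps}_{L^2}\ge c$. In that case
\[
 \norm{xu^\eps}_{L^2}\ge c|t-1|-C\ell\ge\frac c2|t-1| .
\]
This completes the proof of \eqref{eq:b3}. \qed

\end{document}
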